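\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathcal T}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Tight Contact Structures with a Given Page}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed 3--manifold has only finitely many tight contact structures, up to contactomorphism, supported by open books with a given page. Thus on a given manifold the page bounds the Giroux torsion whenever the latter is finite, and the binding numbers of the tight contact structures on the 3--torus tend to infinity. We also characterize the families of tight contact manifolds with bounded support norm and bounded simplicial volume.
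\end{abstract}

\maketitle

\section{Introduction}

Giroux's correspondence \cite{Gi4} makes it possible to measure a contact structure $\xi$ on a closed 3--manifold by the simplest open books that support it. Etnyre and Ozbagci \cite{EO} introduced three such measures. The \emph{support norm} $sn(\xi)$ is the least value of $-\chi(S)$ over all supporting pages $S$. The \emph{support genus} $sg(\xi)$ is the least genus of a page, and the \emph{binding number} $bn(\xi)$ is the least number of boundary components of a page of that genus. Lower bounds are scarce. The available ones concern planar or very small pages, as in \cite{Et,EO,Fa}, or come from the Heegaard genus, which does not see $\xi$.

The natural candidate for a geometric lower bound is the \emph{Giroux torsion}. This is the supremum of the integers $n$ for which $T^2\times[0,1]$, with the contact structure $\ker(\cos(2\pi nt)\,dx+\sin(2\pi nt)\,dy)$, embeds in $(Y,\xi)$. It is infinite for overtwisted structures. Colin, Giroux and Honda \cite{CGH} proved that $Y$ has only finitely many contact structures, up to contactomorphism, with torsion below a given bound. Etnyre and Vela--Vick proposed the following relation with open books.

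\begin{conj}[\cite{EV}]\label{conj}
If $\xi$ is tight, then its Giroux torsion is at most $bn(\xi)$.
\end{conj}

As evidence, they proved that a binding meets every torsion layer. This does not bound the size of the page, since a single binding component may cross many layers. The basic test case is \cite[Question 8.3]{EO}, which asks whether the binding numbers of the tight contact structures on $T^3$ are bounded. Bhupal and Ozbagci \cite{BO} later asked for tight structures on any fixed manifold with increasing binding number or support norm. As far as we know, no examples have been found. We show that every infinite family is an example.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed oriented 3--manifold and $S$ a compact surface. Up to contactomorphism, only finitely many tight contact structures on $Y$ are supported by open books with page $S$.
\end{theorem}

Tightness is necessary, because the overtwisted structures on $S^3$ have bounded support norm \cite[Section 5]{EO}. Together with \cite{CGH}, the theorem shows that torsion and page size control each other.

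\begin{cor}\label{cor}
A set of contact structures of finite Giroux torsion on $Y$ has bounded torsion if and only if it has bounded support norm. If $Y$ is irreducible, then its tight contact structures have unbounded support norm if and only if $Y$ is toroidal.
\end{cor}

So finite torsion is bounded by a function of $Y$, $sg(\xi)$ and $bn(\xi)$. This is a qualitative form of Conjecture~\ref{conj}. The function is not explicit, and we do not obtain the conjectured inequality itself.

On $T^3=(\R/2\pi\Z)^3$ let $\zeta_n=\ker(\cos(nz)\,dx+\sin(nz)\,dy)$, for $n\geq1$. We answer the question of Etnyre and Ozbagci, and show that the value $3n$ suggested in \cite{EO} is too large.

\begin{theorem}\label{thm:torus}
We have $bn(\zeta_n)\to\infty$ and $bn(\zeta_n)\leq 2n+1$.
\end{theorem}

When the manifold is allowed to vary, we obtain a contact version of the J\o rgensen--Thurston theorem on hyperbolic manifolds of bounded volume.

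\begin{theorem}\label{thm:volume}
For a family of closed tight contact 3--manifolds the following are equivalent.
\begin{enumerate}
\item The support norm and the simplicial volume are bounded.
\item There are finitely many Legendrian links in closed contact manifolds such that each member of the family is obtained by contact $(1/k_i)$--surgeries, $k_i\in\Z$, on the components of one of them.
\end{enumerate}
\end{theorem}

The proofs treat a sequence of open books as a fixed contact manifold reglued along surfaces by varying maps. Tightness lets us move these maps across product regions while changing the contact structure in only finitely many ways. This drives an induction on the surfaces. When the induction stops, hyperbolic geometry shows that the remaining maps are visible in the topology of the manifolds.

The scheme resembles the use of finitely many templates for closed braids by Birman and Menasco \cite{BM}. The principle that complicated gluings survive geometrically is developed in \cite{BMNS}. Our cusp estimate adapts an idea of Futer and Schleimer \cite{FS}, and our analysis of Dehn fillings is in the spirit of Gordon \cite{Go}.

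\section{Background and conventions}

We use convex surface theory as in \cite{Gi1,Ho,HKM}, the JSJ decomposition \cite{JS}, and pleated surfaces \cite{CEG}. Manifolds are oriented, and contact structures are positive and cooriented. A subsurface is \emph{essential} if it is connected and none of its boundary circles bounds a disk. Boundary parallel annuli are allowed.

Two contact structures with convex boundary and dividing set $\Gamma$ are \emph{equivalent} if they are joined by a path of such structures. By Gray stability and Giroux flexibility, tightness and the result of gluing depend only on equivalence classes. Cutting along convex disks and applying Eliashberg's uniqueness theorem for the ball \cite{El} shows that a handlebody with a given dividing set has finitely many classes of tight structures.

If $V$ is a compact connected surface with boundary, then $V\times[0,1]$ with dividing set $\partial V\times\{1/2\}$ has exactly one such class. We denote it by $H(V)$. It is the standard neighborhood of a Legendrian graph with ribbon $V$. The contact manifold supported by an open book $(S,\phi)$ is the union of two copies of $H(S)$, glued by the identity on one half of the boundary and by $\phi$ on the other \cite{To}.

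Recall that a non-isolating closed curve in a convex surface, disjoint from the dividing set, can be Legendrian realized. A \emph{fold} supported near the curve then creates two new dividing curves parallel to it \cite[Section 5.3]{Ho}.

\begin{lemma}\label{lem:fold}
Let $F$ be the closure of a component of the complement of the dividing set in a closed convex surface, and let $V\subset\operatorname{int}F$ be essential. After folding along a multicurve in $F-V$, every component of $F-V$ meets the dividing set.
\end{lemma}

\begin{proof}
Let $U$ be a component of $F-V$ missing $\partial F$. If $U$ has positive genus, choose a nonseparating curve in it. Otherwise $U$ has at least two boundary circles, all on $V$, and we choose a curve parallel to one of them. The union of the chosen curves does not separate $F$. It is therefore non-isolating, and we fold along it.
\end{proof}

After these folds, a spine of $V$ can be Legendrian realized with ribbon isotopic to $V$. Taking $V$ to be an annulus shows that $F$ is incompressible if the ambient manifold is tight.

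For a surface $V$ of genus $g$ with $b\geq1$ boundary circles, set $\kappa(V)=3g+b$. The values $1,2,3$ correspond to the disk, the annulus and the pair of pants. If $\kappa(V)\geq4$, a \emph{curve} in $V$ will mean an essential nonperipheral simple closed curve. Cutting along a curve gives surfaces of smaller $\kappa$.

We write $d$ for distance in the curve graph, which is the Farey graph if $\kappa=4$. This graph is Gromov hyperbolic \cite{MM}. The mapping class group $\Mod(V)$, taken relative to the boundary, acts on it with finitely many orbits of edges. If a nontrivial nonperipheral loop can be homotoped off each of two curves, then they are at distance at most $2$.

Let $M$ be a compact irreducible 3--manifold and $R\subset\partial M$ a compact $\pi_1$--injective surface without closed components. An \emph{essential annulus} in $(M,R)$ is a $\pi_1$--injective map $(S^1\times I,S^1\times\partial I)\to(M,R)$ that is not homotopic, as a map of pairs, into $R$.

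\begin{theorem}[Jaco--Shalen, Johannson; see \cite{JS}]\label{thm:js}
There is a submanifold $K\subset M$, meeting $\partial M$ in essential subsurfaces of $R$, such that every essential annulus is homotopic into $(K,K\cap R)$. Each component of $K$ is either an $I$--bundle meeting $R$ in its horizontal boundary, or a Seifert manifold meeting $R$ in fibered annuli.
\end{theorem}

For pared manifolds see \cite{Mo}. Ours will arise by cutting a cusped hyperbolic manifold along an essential surface, with pared locus the remains of the cusp tori. The \emph{window} of a pared manifold $(M,P)$ is an essential $I$--bundle with horizontal boundary in $\partial M-P$, made from the $I$--bundles and thickened frontier annuli of the characteristic submanifold.

\begin{theorem}[Thurston \cite{Th2}]\label{thm:window}
Let $(M,P)$ be pared with $\partial M-P$ incompressible, and let $C$ be a component of the complement of the window. The discrete faithful representations $\pi_1(M)\to PSL_2(\mathbb C)$ that are parabolic on $P$ restrict to a set of representations of $\pi_1(C)$ that is bounded up to conjugacy.
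\end{theorem}

This is the first assertion of \cite[Theorem 0.1]{Th2}. We do not use the second assertion, which was corrected in \cite{Oh}.

\begin{theorem}[Minsky {\cite[Section 3]{Mi1}, \cite[Section 6]{Mi2}}]\label{thm:qc}
Given $V$ and a sufficiently large $L$, there is a constant $B$ with the following property. For every discrete faithful representation $\pi_1(V)\to PSL_2(\mathbb C)$ that is parabolic on $\partial V$, the curves of translation length at most $L$ form a $B$--quasiconvex subset of the curve graph.
\end{theorem}

\begin{theorem}[Thurston \cite{Th1}, Futer--Kalfagianni--Purcell \cite{FKP}]\label{thm:fill}
Let $Q'$ be obtained from a finite volume hyperbolic manifold $Q$ by filling one or more cusps along slopes of length at least $\ell>2\pi$, measured on disjoint embedded cusp neighborhoods. Then $Q'$ is hyperbolic and
\[
\bigl(1-(2\pi/\ell)^2\bigr)^{3/2}\vol(Q)\leq\vol(Q')<\vol(Q).
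\]
\end{theorem}

We normalize the simplicial volume $\|Y\|$ to equal the volume of a hyperbolic manifold. It vanishes for Seifert manifolds and does not increase under Dehn filling. It is additive under connected sums and under gluing along incompressible tori \cite{Gr,Th1}.

\section{The reduction of templates}

We prove Theorems~\ref{thm:main} and~\ref{thm:volume} by examining an arbitrary sequence of tight contact manifolds with a common page. In this section we find an efficient description of a subsequence.

A \emph{template} is a compact tight contact manifold $(M,\xi)$ with convex boundary, possibly disconnected, such that the dividing set cuts each component $\Sigma$ of $\partial M$ into two connected diffeomorphic surfaces $F_+$ and $F_-$. These are the \emph{faces} of $\Sigma$, and we put $\kappa(\Sigma)=\kappa(F_+)$. A \emph{core} of a face is the complement of an open collar of its boundary. We call $\Sigma$ \emph{large} if $\kappa(\Sigma)\geq4$.

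A \emph{closing} of $\Sigma$ is a diffeomorphism $F_+\to F_-$ fixing the common boundary. It determines an attachment of $H(F_+)$ to $\Sigma$, in which the interval fibers join points to their images. Given closings $f$ of all the boundary components, let $M(f)$ be the connected sum of the resulting closed contact manifolds. The template \emph{carries} a sequence $(Y_n,\xi_n)$ if $(Y_n,\xi_n)\cong M(f_n)$ for some closings $f_n$. For example, $H(S)$ carries every sequence supported by open books with page $S$. All sequences in this section consist of tight manifolds.

The \emph{complexity} of $M$ is the list of the numbers $\kappa(\Sigma)$ in nonincreasing order. These lists are well ordered lexicographically. Replacing one entry by any finite number of smaller ones lowers the complexity.

A \emph{product} in $M$ is a submanifold $J=V\times[0,1]$ meeting $\partial M$ exactly in $V_0=V\times\{0\}$ and $V_1=V\times\{1\}$, where these are essential subsurfaces in the interiors of two different faces. If $\psi$ is a diffeomorphism of $V$ equal to the identity near $\partial V$, let $\hat\psi$ be $\psi\times\mathrm{id}$ on $J$ and the identity elsewhere. The next lemma is the main use of tightness.

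\begin{lemma}\label{lem:orbit}
For a fixed product $J$, the contact structures $\hat\psi_*\xi$ lie in finitely many equivalence classes.
\end{lemma}

\begin{proof}
The class of $\hat\psi_*\xi$ is unchanged if we replace $\xi$ by an equivalent structure.

Suppose first that every component of $\partial M-(V_0\cup V_1)$ meets the dividing set $\Gamma$. This part of the argument applies to any tight manifold with convex boundary. Join the boundary circles of $V_0$ and $V_1$ to $\Gamma$ by disjoint arcs outside $V_0\cup V_1$. Enlarge $J$ to a neighborhood $J^+$ by pushing a finger along each arc and slightly across $\Gamma$. The frontier $A$ of $J^+$ is a union of annuli, and $\partial A$ is non-isolating. We may therefore assume that $A$ is convex with Legendrian boundary.

All the structures $\hat\psi_*\xi$ agree near $A$ and outside $J^+$. After edge rounding, they restrict to tight structures on the handlebody $J^+$ with the same dividing set. There are finitely many classes of these, and regluing along $A$ proves the lemma in this case.

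In general, apply Lemma~\ref{lem:fold} to $V_0$ and $V_1$, and Legendrian realize the resulting multicurve. Choose an invariant collar $\partial M\times[-1,0]$ on which $\xi=\ker(\beta+u\,dt)$, with $u=\pm1$ near $V_0\cup V_1$. After an isotopy of $J$, we may take every $\hat\psi$ to be independent of $t$ on the collar. Fold $\partial M\times\{-1/2\}$ along the multicurve. The folded surface divides $M$ into an inner part $M'$ and an outer layer $U$, both preserved by $\hat\psi$. By the first case, the restrictions of $\hat\psi_*\xi$ to $M'$ lie in finitely many classes.

On $U$ consider the forms
\[
(1-s)\beta+s\,\hat\psi_*\beta+u\,dt,\qquad 0\leq s\leq1.
\]
They vary only over $V_0\cup V_1$. There the contact condition says that the differential of the form is an area form of a prescribed sign, which is a convex condition. So all these forms are contact. The characteristic foliations on $\partial U$ vary only in the copies of $V_0$ and $V_1$, where the divergence keeps its sign. Hence $\partial U$ stays convex with the same dividing set. Thus $\hat\psi_*\xi$ and $\xi$ are equivalent on $U$, and the lemma follows.
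\end{proof}

Suppose that $M$ carries a sequence. We use three moves, each of which may require passing to a subsequence.

\emph{Filling.} If infinitely many of the closings of $\Sigma$ are isotopic, attach the corresponding handlebody to $M$. The result is tight because the manifolds in the sequence are tight. This removes $\Sigma$.

\emph{Sliding.} Given a product $J$ and any sequence $\psi_n$, Lemma~\ref{lem:orbit} lets us assume that the class of $(\hat\psi_n)_*\xi$ is constant. With this contact structure, $M$ carries the subsequence with closings $\hat\psi_nf_n\hat\psi_n^{-1}$. The complexity is unchanged.

\emph{Splitting.} Suppose the closings of $\Sigma$ have the form $f'_n\psi_n$, with $\psi_n$ supported in a fixed essential subsurface $V\subset F_+$. By Lemma~\ref{lem:fold}, a collar of $\Sigma$ contains a Legendrian graph whose ribbon is parallel to $V$. Remove its standard neighborhood $H(V)$. The new template carries the sequence, and contains a product joining $V$ to the core of a face of the new boundary component. Now slide by $\psi_n$. The closings of $\Sigma$ become $f'_n$, at the cost of one new boundary component with faces diffeomorphic to $V$.

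If a product joins the cores of the two faces of $\Sigma$, it identifies them. Composing a closing $f_n$ with this identification gives a \emph{return map} $\phi_n$ of the core of $F_+$. When $\Sigma$ is large, let $\tau_n=\lim_k d(c,\phi_n^kc)/k$ be its stable translation length.

\begin{prop}\label{prop:reduce}
A sequence of tight contact manifolds carried by a template has a subsequence carried by a template $M$ with the following properties.
\begin{enumerate}
\item[(R1)] The components of $M$ with nonempty boundary are irreducible. Each component of $\partial M$ is a torus or is large.
\item[(R2)] On a torus component with dividing slope $\lambda$, the meridians of the attached solid tori are $\mu+k_n\lambda$, where $\mu$ meets $\lambda$ once and $|k_n|\to\infty$.
\item[(R3)] On a large component, $d(f_n(c_+),c_-)\to\infty$ for any fixed curves $c_\pm\subset F_\pm$.
\item[(R4)] No product joins the core of a face to a different component of $\partial M$.
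\item[(R5)] If a product joins the cores of the faces of a large component, then $\tau_n\to\infty$.
\end{enumerate}
\end{prop}

We call such a template, with its closings, \emph{reduced}.

\begin{proof}
Choose a template of least complexity among those carrying some subsequence. Filling shows that it has no sphere boundary component. Cutting along convex spheres and capping with standard balls preserves tightness \cite{Co1} and complexity. So we may replace the template by the disjoint union of its prime summands.

The mapping class group of a pair of pants is generated by three commuting boundary twists. Hence a component with $\kappa=3$ could be replaced by three tori, by splitting three times and filling. This proves (R1). Property (R2) follows by filling.

Suppose (R3) fails, and write $f_n=f_1\eta_n$ with $\eta_n\in\Mod(F_+)$. Fix a curve $c_0$. Along a subsequence there are paths $c_0,c_{1,n},\dots,c_{r,n}=\eta_n(c_0)$ of a fixed length $r$. The stabilizer of a vertex has finitely many orbits on its neighbors. So, along a further subsequence, $c_{1,n}=s_{0,n}(c_1)$ with $c_1$ fixed and $s_{0,n}$ stabilizing $c_0$. Apply $s_{0,n}^{-1}$ to the rest of the path and repeat. This gives
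\[
\eta_n=s_{0,n}s_{1,n}\cdots s_{r,n}\,g,
\]
where $g$ is fixed and $s_{j,n}$ stabilizes a fixed curve $c_j$.

The stabilizer of $c_j$ has a subgroup of index at most two whose elements are products of one mapping class supported in each component of $F_+-c_j$. Pass to a subsequence and move the constant factors to the left by conjugation. We obtain $f_n=f'\psi_{1,n}\cdots\psi_{q,n}$, with $f'$ fixed and each $\psi_{j,n}$ supported in a fixed essential subsurface of smaller $\kappa$. Splitting $q$ times and filling lowers the complexity, a contradiction.

If (R4) fails, we can slide so that the closings of the component containing the given core become constant, and then fill it.

Finally, suppose $\tau_n$ is bounded along a subsequence. Since the curve graph is hyperbolic, $\phi_n$ moves some curve $c_n$ a bounded distance. Sliding by $\psi_n$ conjugates $\phi_n$ by $\psi_n$, so we can make $c_n$ constant. The result is a template of least complexity violating (R3), which is impossible.
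\end{proof}

Tightness also excludes one kind of $I$--bundle altogether.

\begin{lemma}\label{lem:twisted}
The core $V$ of a face of a large component is not the horizontal boundary of a twisted $I$--bundle in $M$.
\end{lemma}

\begin{proof}
Reversing the coorientation if necessary, assume the face is positive. Take $\partial V$ close to the dividing set. The characteristic foliation points out of $V$ and has only positive singularities. So $\partial V$ is a positive transverse link with self-linking number $-\chi(V)>0$ relative to $V$.

The vertical boundary of the $I$--bundle is a union of annuli bounded by the same link. It is homologous to $V$ relative to the link, so it defines the same self-linking number. By the Bennequin--Eliashberg inequality \cite{El}, this number is at most $0$, a contradiction.
\end{proof}

\section{The fillings of a reduced template}

Throughout this section $M$ is a component of a reduced template with $\partial M\neq\emptyset$, and $Y_n=M(f_n)$. Assertions are made for large $n$, and ``bounded'' means bounded independently of $n$. Our aim is to show that the topology of $Y_n$ changes with $n$.

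Let $R$ be the union of the cores of the faces of the large components. It is $\pi_1$--injective, by the remark after Lemma~\ref{lem:fold}. Gluing these cores in pairs by $f_n$ gives an irreducible manifold $N_n$ bounded by tori. It contains a properly embedded $\pi_1$--injective surface $W$, the image of $R$. We may assume that the gluing maps agree outside a fixed core $W^\circ$ of $W$, so that $N_n-W^\circ$ is independent of $n$.

The manifold $Y_n$ is a Dehn filling of $N_n$. A boundary torus of $N_n$ either contains one circle of $\partial W$ and is filled along a slope meeting that circle once, or is a torus of $\partial M$ and is filled as in (R2).

Apply Theorem~\ref{thm:js} to $(M,R)$. Suppose a component $J$ of $K$ contains a core of a face. Then $J$ is an $I$--bundle, and it is a product bundle by Lemma~\ref{lem:twisted}. Its other end has negative Euler characteristic, so it does not lie in the same face. By (R4) it lies in the opposite face. Being essential and diffeomorphic to that face, it is a core. In this case we call the corresponding component of $W$ \emph{fibered}. Its return map $\phi_n$ is pseudo-Anosov by (R5).

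If a component of $W$ is not fibered, each of its two faces contains a curve disjoint from $K$. Fix such curves, and write $c_+$ and $c_-$ for their images in $W$. An end of an essential annulus on the side $\pm$ can be homotoped off $c_\pm$. By (R3), $d(c_+,c_-)\to\infty$.

\begin{lemma}\label{lem:annuli}
Let $W_i$ be a component of $W$, and let $G=\pi_1(W_i)\subset\pi_1(N_n)$.
\begin{enumerate}
\item Suppose $\gamma\in G$ is nontrivial and nonperipheral, and $g\gamma g^{-1}\in G$ for some $g\notin G$. If $W_i$ is not fibered, then $\gamma$ can be homotoped off $c_+$ or $c_-$. If $W_i$ is fibered, then $g$ normalizes $G$ and acts as a nonzero power of $\phi_n$.
\item A singular torus that is cut by $W$ into essential annuli of $(M,R)$ meets $W_i$ only in peripheral loops.
\end{enumerate}
\end{lemma}

\begin{proof}
In the universal cover of $N_n$, the element $\gamma$ preserves the lift $\widetilde W_i$ with stabilizer $G$, and also $g^{-1}\widetilde W_i$. It therefore preserves every lift of $W$ separating them. Each consecutive pair of these lifts gives an essential annulus in $(M,R)$. If $W_i$ is not fibered, the first annulus proves (1). If it is fibered, each annulus in turn has a nonperipheral end on $J$. It is therefore homotopic into $J$ and runs from one end of $J$ to the other. So $g^{-1}\widetilde W_i$ is reached by crossing successive lifts of $J$, which proves (1).

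For (2), consider a nonperipheral loop of intersection. If $W_i$ is not fibered, the loop can be homotoped off both $c_+$ and $c_-$, so $d(c_+,c_-)\leq2$. If $W_i$ is fibered, following the annuli around the torus shows that the loop is periodic under $\phi_n$. Both conclusions are false.
\end{proof}

\begin{lemma}\label{lem:jsj}
There is a system of tori $\TT\subset N_n-W^\circ$, independent of $n$, cutting $N_n$ into hyperbolic and Seifert pieces as follows.
\begin{enumerate}
\item The pieces containing a component of $W^\circ$ are hyperbolic. Cutting them along $W$ gives pared manifolds independent of $n$. The other pieces are themselves independent of $n$.
\item Fibrations of adjacent Seifert pieces do not match. If $\TT\neq\emptyset$, no piece is a solid torus or $T^2\times I$.
\item Starting from $\partial N_n$, each annulus of $W-W^\circ$ either stays in one piece, or crosses one Seifert piece vertically and then stays in the piece containing the adjacent component of $W^\circ$.
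\end{enumerate}
\end{lemma}

\begin{proof}
Fix one large index $n_0$. Let $\TT$ be the JSJ system of $N_{n_0}$, taken to be empty if this manifold is Seifert fibered, and isotope it to meet $W$ minimally. By Lemma~\ref{lem:annuli}(2) the circles of intersection are peripheral in $W$. So we may assume that $\TT$ misses $W^\circ$, and it then lies in every $N_n$. Statement (2) holds by minimality of the JSJ system.

Suppose the core of $W_i$ lies in a Seifert piece of $N_{n_0}$. The fiber does not belong to the nonabelian free group $G$, but it commutes with a subgroup of index at most two in $G$. This subgroup contains filling loops, contradicting Lemma~\ref{lem:annuli}(1). So the piece is hyperbolic.

The remaining components of $W$ cut along $\TT$ are annuli, essential in their pieces. Each therefore lies in a Seifert piece and is vertical for some fibration. Two of them cannot be consecutive, by (2). This proves (3).

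Let $Q_n$ be a piece containing part of $W^\circ$. Cutting it along $W$ gives manifolds $(M',P')$ independent of $n$, and these are pared because $Q_{n_0}$ is hyperbolic. It remains to prove that $Q_n$ is hyperbolic. Homotope a $\pi_1$--injective singular torus in $Q_n$ to meet $W$ minimally. The resulting annuli are essential in the pairs $(M',M'\cap R)$. They are also essential in $(M,R)$, because $M'$ is $\pi_1$--injective in $M$ and meets a component of $R$, if at all, in a deformation retract. By Lemma~\ref{lem:annuli}(2) their ends are peripheral, so the ends can be pushed into $P'$.

The pared condition now lets us homotope each annulus, relative to its ends, into $P'$. It also shows that a torus missing $W$ is homotopic into $P'$. Thus every such torus is peripheral. Since $\pi_1(Q_n)$ contains a nonabelian free group, Thurston's hyperbolization theorem \cite{Mo} applies.
\end{proof}

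In each hyperbolic piece $Q_n$, choose the cusp neighborhoods on whose boundaries the shortest slope has a fixed small length $\epsilon$. They are disjoint and embedded by the Margulis lemma, and their boundary areas are bounded below. We identify their boundaries with the tori of $\partial Q_n$. If $\ell$ denotes length and $\Delta$ denotes intersection number, then slopes on such a torus $T$ satisfy
\begin{equation}\label{eq:area}
\ell(s)\,\ell(\nu)\geq\Delta(s,\nu)\area(T).
\end{equation}
We say that slopes $s_n$ on a fixed torus \emph{tend to} a slope $\lambda$ if $s_n\neq\lambda$ and $s_n\to\lambda$ in $\R P^1$. Then $\Delta(s_n,\nu)\to\infty$ for each fixed slope $\nu\neq\lambda$.

We need two observations.

(A) Let $H$ be a horoball covering the cusp at $T$. Suppose $z\in\mathbb H^3$ is moved a bounded distance by a nontrivial element $u$ of the stabilizer of $H$, and by an element $v$ outside this stabilizer. Since $vH\cap H=\emptyset$, the point $z$ is not deep inside $H$. Since $u$ translates $\partial H$ by at least $\epsilon$, it is not far outside $H$. So $z$ is at bounded distance from $\partial H$, and $u$ has bounded length on $T$.

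(B) Let $Z\to Q_n$ be a $\pi_1$--injective pleated surface of bounded topology, with a puncture $p$ in the cusp at $T$. Expand the horocusp of $Z$ at $p$ until it first touches itself, at a point $z$. Its boundary length equals its area, so is at most $2\pi|\chi(Z)|$. Traversing this horocycle from its two branches at $z$ gives noncommuting parabolics $u$ and $v$, both moving a lift of $z$ a bounded distance. By (A), the slope of $p$ has bounded length, and the horoballs of $u$ and $v$ are a bounded distance apart.

Let $a$ be the geodesic arc from $p$ to $p$ through $z$. A neighborhood of $a\cup p$ is a pair of pants carrying $u$ and $v$. Its two boundary circles are homotopic to the two loops into which $z$ cuts the horocycle. If $Z$ is not a pair of pants, one of them is a curve $b$ of length at most $2\pi|\chi(Z)|$.

\begin{lemma}\label{lem:cusp}
Let $T$ be a boundary torus of a hyperbolic piece $Q_n$.
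\begin{enumerate}
\item If $T$ meets $W$, then $\area(T)\to\infty$, and $\ell(s_n)\to\infty$ for any slopes $s_n$ different from that of $W\cap T$.
\item Suppose $T$ misses $W$ and $s_n$ tends to $\lambda$. Then $\ell(s_n)\to\infty$, unless an embedded annulus in $Q_n$ cut along $W$ joins $\lambda$ to a curve in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:jsj}, some component $W_i$ meets $Q_n$ in a core with a boundary circle $p$ on $T$. Its slope has bounded length by (B). So by \eqref{eq:area} it suffices to show that the area tends to infinity.

We first find curves $y_+,y_-\subset W_i$ of bounded length in $Q_n$ with $d(y_+,y_-)\to\infty$. Suppose $W_i$ is not fibered. Then neither side of it has a core in the window of the adjacent pared manifold, since a filling loop is not an end of an essential annulus. Choose on each side a fixed curve outside the window. These curves $y_\pm$ have bounded length by Theorem~\ref{thm:window}. Their distance tends to infinity by (R3), and $d(y_\pm,c_\pm)$ is constant.

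If $W_i$ is fibered, take a shortest curve $y_+$ on a pleated surface homotopic to it, and put $y_-=\phi_n(y_+)$. Then $d(y_+,y_-)\geq\tau_n$. The nonabelian group $G=\pi_1(W_i)$ fixes just one vertex of the tree dual to $\TT$, so its normalizer lies in $\pi_1(Q_n)$. Thus $y_+$ and $y_-$ are homotopic in $Q_n$ and have the same bounded length.

Fix an integer $m$, and a number $E$ that is large compared with the constants below, all of which are independent of $m$, $E$ and $n$. For large $n$, Theorem~\ref{thm:qc} gives curves $y_1,\dots,y_m$ of bounded length, with $y_j$ within $B$ of the point at distance $jE$ from $y_+$ on a geodesic to $y_-$. In the nonfibered case they are far from $c_+$ and $c_-$. A parabolic element of $G$ commutes with an element outside $G$. So Lemma~\ref{lem:annuli}(1) shows, in either case, that no $y_j$ is parabolic.

Realize $y_j$ by a pleated surface and apply (B) at $p$. We get parabolics $u_j,v_j$, an arc $a_j$ and a curve $b_j$. The curves $b_j$ and $y_j$ have bounded length on the same hyperbolic surface. Hence $d(b_j,y_j)$ is bounded, by the collar lemma.

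We claim that the $m$ ordered pairs of horoballs of $(u_j,v_j)$ are inequivalent under $\pi_1(Q_n)$. Suppose $g$ takes the $j$th pair to the $k$th, with $j\neq k$. The four parabolics all represent the slope of $p$, so
\[
gu_jg^{-1}=u_k^{\pm1},\qquad gv_jg^{-1}=v_k^{\pm1}.
\]
If $g\in G$, then $a_j$ and $a_k$ are isotopic. Thus $d(b_j,b_k)\leq1$, contrary to the choice of $E$.

If $g\notin G$, apply Lemma~\ref{lem:annuli}(1) to a nonperipheral element $\gamma$ of the nonabelian group $\langle u_j,v_j\rangle$. Note that $\gamma$ can be homotoped off $b_j$. In the nonfibered case we find that $b_j$ is within distance $2$ of $c_+$ or $c_-$, again contrary to the choice of $E$. In the fibered case a nonzero power of $\phi_n$ takes $a_j$ to $a_k$. Then $\tau_n\leq d(b_j,b_k)+1\leq(m+1)E$, which fails for large $n$. This proves the claim.

Place a horoball covering the cusp at height $1$ in the upper half space. By the claim and (B), there are $m$ other horoballs, inequivalent under $\pi_1(T)$, with Euclidean diameters at least some constant $\rho>0$. They and their translates are disjoint, so their centers are at least $\rho$ apart. Hence $\area(T)\geq m\pi\rho^2/4$ for large $n$. Since $m$ was arbitrary, (1) follows.

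(2) By \eqref{eq:area} it suffices to find a fixed slope $\nu\neq\lambda$ of bounded length. This is immediate if $Q_n$ is independent of $n$. Otherwise $T$ lies in one of the pared manifolds $M'$, in a component $C$ of the complement of its window. If $\pi_1(C)$ is larger than $\pi_1(T)$, then Theorem~\ref{thm:window} and (A) bound the length of every fixed slope.

If the two groups are equal, then $C\cong T\times I$. Since $\pi_1(M')$ is nonabelian, $C$ has a frontier annulus. A boundary circle of this annulus lies in $R$, and is joined to a slope $\nu$ on $T$ by an embedded annulus in $C$. This circle is nonperipheral in $R$ because $T$ misses $W$. By hypothesis, $\nu\neq\lambda$. Cut $W\cap Q_n$ along the circle. An adjacent component has only parabolic boundary circles, so it is represented by a pleated surface with a puncture of slope $\nu$ on $T$. By (B), $\nu$ has bounded length.
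\end{proof}

We now fill $N_n$. Some Seifert pieces may become solid tori, and we absorb these into the filling one at a time. At each stage we have a collection of tori, called \emph{plugs}, bounding disjoint solid tori in $Y_n$. Initially the plugs are the components of $\partial N_n$. Each plug $T$ has a meridian $s_n$ and a fixed slope $\lambda_T$. For an initial plug, $\lambda_T$ is the slope of $\partial W$ or the dividing slope. For a later plug, it is the fiber of the Seifert piece just inside $T$.

\begin{lemma}\label{lem:plug}
The plugs can be chosen so that no remaining Seifert piece becomes a solid torus when its plugs are filled, and so that the following hold.
\begin{enumerate}
\item A plug on a remaining Seifert piece is either \emph{regular}, meaning that it lies in $\partial N_n$ and $\lambda_T$ is the fiber, or \emph{singular}, meaning that filling it adds an exceptional fiber whose order tends to infinity.
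\item For a plug on a hyperbolic piece, $\ell(s_n)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We maintain two conditions, both true initially.
\begin{enumerate}
\item[(P1)] If $T$ meets $W$, it does so in the slope $\lambda_T$, and $s_n\neq\lambda_T$.
\item[(P2)] If $T$ misses $W$, then $s_n$ tends to $\lambda_T$. Moreover $\lambda_T$ is the dividing slope of a torus of $\partial M$, or is joined to one by an embedded annulus in $M$ lying inside $T$.
\end{enumerate}
Let $X$ be a remaining Seifert piece with fiber $\sigma$, and let $T$ be a plug on it. If $\lambda_T=\sigma$, then $T\subset\partial N_n$ by Lemma~\ref{lem:jsj}(2). So $T$ is regular, and filling it adds a regular fiber. If $\lambda_T\neq\sigma$, then $T$ misses $W$ by Lemma~\ref{lem:jsj}(3). So $\Delta(s_n,\sigma)\to\infty$ by (P2), and $T$ is singular.

Suppose filling the plugs turns $X$ into a solid torus, with boundary $T'$. Replace these plugs by $T'$, and set $\lambda_{T'}=\sigma$. Condition (P1) holds because the fiber of a Seifert fibered solid torus is not a meridian.

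To check (P2), suppose $T'$ misses $W$. An annulus of $W$ in $X$ leads to a hyperbolic piece, so it would have to cross $T'$. Hence $X$ misses $W$. Two regular plugs would be joined by a vertical annulus, contradicting (R4), so $X$ has at most one. The filled base is a disk with at most one cone point, and $X$ is neither a solid torus nor $T^2\times I$. It follows that $X$ has exactly one regular plug, together with either one exceptional fiber or one singular plug.

Write $\mu+k_n\sigma$ for the meridian of the regular plug. Filling along $\mu$ instead would give a meridian $s'_n$ on $T'$ that is either constant and different from $\sigma$, or tends to a slope different from $\sigma$. The actual meridian is obtained from $s'_n$ by $\pm k_n$ Dehn twists along $\sigma$. In an affine coordinate on $\R P^1$ with $\sigma=\infty$, it is $s'_n\pm k_n$ with $s'_n$ bounded. So it tends to $\sigma$. A vertical annulus joins $T'$ to the regular plug, and (P2) holds.

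The process stops because there are finitely many pieces, and we have proved (1). Statement (2) follows from (P1), (P2) and Lemma~\ref{lem:cusp}. Indeed, the exceptional annulus in Lemma~\ref{lem:cusp}(2), extended by the annulus in (P2) and thickened, would contradict (R4).
\end{proof}

By Theorem~\ref{thm:fill}, the hyperbolic pieces remain hyperbolic when their plugs are filled. The filled Seifert pieces are closed or have incompressible boundary. So the remaining tori of $\TT$ are incompressible in $Y_n$, and $\|Y_n\|$ is the sum of the volumes of the filled hyperbolic pieces.

\begin{prop}\label{prop:large}
If $\partial M$ has a large component, then $\|Y_n\|\to\infty$.
\end{prop}

\begin{proof}
A piece containing part of $W^\circ$ has a cusp whose area, and hence volume, tends to infinity by Lemma~\ref{lem:cusp}(1). Apply Lemma~\ref{lem:plug}(2) and Theorem~\ref{thm:fill}.
\end{proof}

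\begin{prop}\label{prop:tori}
If all the $Y_n$ are homeomorphic to a manifold $Y$, then $Y$ is a lens space, $S^3$ or $S^1\times S^2$.
\end{prop}

\begin{proof}
Suppose not. By Proposition~\ref{prop:large}, $\partial M$ consists of tori, so $N_n=M$. If a hyperbolic piece had a plug, then by Theorem~\ref{thm:fill} the numbers $\|Y_n\|$ would converge to a limit strictly larger than each of them. So all plugs lie on Seifert pieces. There is at least one plug, and by (R4) each piece has at most one regular plug.

Suppose $Y_n$ is a single filled Seifert piece. Apart from the manifolds excluded in the statement, a closed manifold has finitely many Seifert fibrations up to isomorphism. So there is no singular plug. There is then exactly one regular plug, and the Euler number is $e_0\pm k_n$ for a constant $e_0$. This is unbounded, a contradiction.

Otherwise $Y$ is irreducible, and the filled pieces have nonempty incompressible boundary. We use two standard consequences of JSJ theory. First, $Y$ has finitely many systems of disjoint, pairwise nonparallel incompressible tori, up to homeomorphism. Second, a Seifert manifold with nonempty incompressible boundary, other than $T^2\times I$, has at most two fibrations up to isotopy. These facts bound the orders of the exceptional fibers in the filled pieces. So again all plugs are regular.

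Filling the plug on a piece $X$ along $\mu+k_n\sigma$ is the same as filling along $\mu$ and changing the gluing on one boundary torus of $X$ by $\pm k_n$ twists along $\sigma$. Call a filled piece \emph{thin} if it is $T^2\times I$. Every thin piece has a plug. In a basis beginning with $\sigma$, it contributes the matrix $I+k\mathsf E$ to the gluing, where $k=\pm k_n$ and $\mathsf E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

If all the pieces are thin, then $Y_n$ is a torus bundle with monodromy
\[
A_1(I+k^{(1)}\mathsf E)\cdots A_r(I+k^{(r)}\mathsf E).
\]
Here the $A_j$ are fixed, and their lower left entries are nonzero because adjacent fibrations do not match. The trace has degree at most one in each $k^{(j)}$. The coefficient of $k^{(1)}\cdots k^{(r)}$ is the product of those lower left entries. Since every $|k^{(j)}|\to\infty$, the trace is unbounded. So is the order of the torsion subgroup of $H_1(Y_n)$, a contradiction.

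In the remaining case, the pieces that are not thin are joined by chains of thin pieces, possibly empty. Mark a slope on each boundary torus of each piece that is not thin. For a Seifert piece, mark the fiber. For a hyperbolic piece, mark any fixed slope, different from the fiber of the adjacent piece if that piece is Seifert.

Choosing one torus from each chain gives a system of pairwise nonparallel incompressible tori. By the two facts above, and the finiteness of the mapping class groups of the hyperbolic pieces, we may pass to a subsequence whose members are related by homeomorphisms matching up the tori, the pieces and the marks.

If some chain has $r\geq1$ thin pieces, the intersection number of the marks at its ends is, up to sign, the lower left entry of
\[
A_0(I+k^{(1)}\mathsf E)A_1\cdots(I+k^{(r)}\mathsf E)A_r.
\]
The coefficient of $k^{(1)}\cdots k^{(r)}$ is again the product of the nonzero lower left entries of the $A_j$. So this intersection number is unbounded, a contradiction.

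If there are no thin pieces, take a filled piece containing a plug, and fill its boundary along the marks of its neighbors. The resulting closed Seifert fibration has Euler number $e_0\pm k_n$. Our homeomorphisms preserve its absolute value, which gives the final contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $\xi_n$ are pairwise noncontactomorphic tight structures on $Y$, all supported by open books with page $S$. By Proposition~\ref{prop:reduce}, a subsequence is carried by a reduced template. Each filled component of the template is a connected summand of $Y$. By uniqueness of prime decompositions, we may assume that its oriented diffeomorphism type is constant.

By Proposition~\ref{prop:tori}, each component with boundary fills to a lens space, $S^3$ or $S^1\times S^2$. These have finitely many tight contact structures \cite{El,Ho}. The closed components of the template are fixed contact manifolds. So the connected sums $(Y,\xi_n)$ represent finitely many contactomorphism types, a contradiction.
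\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Only finitely many surfaces satisfy a given bound on $-\chi$. So by Theorem~\ref{thm:main}, a set of tight structures on $Y$ has bounded support norm exactly when it represents finitely many contactomorphism types. For structures of finite torsion, this is equivalent to bounded torsion by \cite{CGH}. An irreducible manifold has infinitely many types of tight structures if it is toroidal \cite{Co2,HKM}, and finitely many otherwise \cite{CGH}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Assume (2). Each Legendrian link lies on a page of a supporting open book, with contact framing equal to the page framing. The surgeries change only the monodromy, so the support norm is bounded. The simplicial volume is bounded by that of the link exteriors.

Now assume that (1) holds and (2) fails. Up to contactomorphism, there are countably many Legendrian links in closed contact manifolds. Enumerate them, and choose a member $(Y_n,\xi_n)$ of the family that is not obtained from any of the first $n$ links. A subsequence has a common page, so a further subsequence is carried by a reduced template.

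By Proposition~\ref{prop:large} and additivity of simplicial volume, the template has only torus boundary components. Fix closings for them. The cores of the attached solid tori form a Legendrian link, and all other closings are obtained by contact $(1/k_i)$--surgeries on it. This contradicts the choice of the sequence.
\end{proof}

\section{The binding numbers of the 3--torus}

It remains to construct the open books in Theorem~\ref{thm:torus}. We use the building blocks of Van Horn-Morris \cite{VH}, organized by a lattice polygon as in Dehornoy's work on $\zeta_1$ \cite{De}. The saving comes from a polygon that turns through nearly $\pi$ at each vertex, on average.

\begin{lemma}\label{lem:polygon}
The structure $\zeta_n$ is supported by a genus one open book with $2n+1$ binding components.
\end{lemma}

\begin{proof}
After rescaling, $\zeta_n$ is the kernel of $\alpha=r(\theta)\cdot dq$, where $q\in\R^2/\Z^2$, $\theta\in\R/2\pi n\Z$ and $r(\theta)=(\cos\theta,\sin\theta)$. The Reeb field is $r(\theta)$, tangent to the level tori. With indices modulo $2n+1$, set
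\[
w_0=(0,1),\qquad w_j=(-1)^j(1,-j)\quad(1\leq j\leq 2n).
\]
Then $\det(w_{j-1},w_j)=1$ and $w_{j-1}+w_{j+1}=-t_jw_j$, where $t_0=2n-1$, $t_1=t_{2n}=1$, and the other $t_j$ equal $2$. Consecutive edges of the polygon $(w_j)$ have determinant $2+t_j>0$, so it is locally strictly convex.

The vectors $(0,1),(1,-1),\dots,(1,-2n),(0,-1)$ turn clockwise through a total angle of $\pi$. Hence the $w_j$ turn counterclockwise through $(2n+1)\pi-\pi=2\pi n$. We can therefore write the outward normal of the edge $[w_{j-1},w_j]$ as $r(\theta_j)$, where $0<\theta_{j+1}-\theta_j<\pi$ and the $\theta_j$ go once around $\R/2\pi n\Z$. The function $w_j\cdot r(\theta)$ is positive at $\theta_j$ and $\theta_{j+1}$, and hence between them.

Between these two levels define $\Pi(q,\theta)=w_j\cdot q\in\R/\Z$. Near the level $\theta_j$, use the torus coordinates $s=w_{j-1}\cdot q$ and $u=(w_j-w_{j-1})\cdot q$. The circle $B_j=\{u=0,\ \theta=\theta_j\}$ is a Reeb orbit. Fix a smooth map
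\[
g\colon(\R/\Z\times[-1,1])-\{(0,0)\}\to\R/\Z
\]
equal to $0$ near the lower boundary, to $u$ near the upper boundary, and to an angular coordinate near the puncture. For $|\theta-\theta_j|\leq\delta$, replace $\Pi$ by $s+g(u,(\theta-\theta_j)/\delta)$.

On the Reeb field, $ds$ is bounded below by a positive constant in this region, and $du=O(|\theta-\theta_j|)$. Also $|\partial_ug(u,t)|\leq C/|t|$. So the term involving $g$ contributes $O(\delta)$, and for small $\delta$ the form $d\Pi$ is positive on the Reeb field. Thus $\Pi$ is an open book with binding $\bigcup B_j$ and pages transverse to the Reeb flow.

The oriented local model is the same at every $B_j$, so $\alpha$ has the same sign on all the oriented binding components. By Stokes' theorem this sign is positive, and the open book supports $\zeta_n$. A page consists of $2n+1$ pairs of pants joined cyclically by annuli. It has genus one and $2n+1$ boundary components.
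\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Each $\zeta_n$ is weakly filled by $T^2\times D^2$ \cite{Gi2}. Fillings of planar contact structures are negative definite \cite{Et}, so $\zeta_n$ is not planar. By Lemma~\ref{lem:polygon}, $sg(\zeta_n)=1$ and $bn(\zeta_n)\leq 2n+1$. The structures $\zeta_n$ are tight and pairwise noncontactomorphic \cite{Gi3,Ka}. By Theorem~\ref{thm:main}, each genus one surface is a page for only finitely many of them. Hence $bn(\zeta_n)\to\infty$.
\end{proof}

\end{document}
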